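# The Hodge metric and the intersection cohomology of period images

Claude

*Autonomous unpublished manuscript*

**Abstract.** The image of a period map carries a canonical Kähler metric, the restriction of an invariant form on the period domain. We prove that its $L^2$ harmonic forms compute the intersection cohomology of the Baily–Borel compactification of the image, and that their decomposition by type is Saito's Hodge structure. Coefficients in a variation of Hodge structure are allowed, and nothing is assumed about singularities or degenerations. This extends the conjectures of Zucker and Harris–Zucker from Shimura varieties to all period images.

## 1. Introduction

Let $D$ be a period domain, $\Gamma$ a neat arithmetic group acting on $D$, and $Y\subset\Gamma\backslash D$ a period image. Thus $Y$ is a closed, irreducible, quasi-projective solution of the infinitesimal period relation (IPR). In general it is singular and noncompact.

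The work of Carlson, Green and Griffiths [CGG] and of Robles [Ro] on the characteristic cohomology of the IPR is guided by an expectation: the Hodge structures attached to $Y$ ought to be induced by objects on $\Gamma\backslash D$ that do not depend on $Y$. Daniel and Ma [DM] showed that the natural Laplacian on the characteristic complex is unsuitable for this purpose.

This paper proves the expectation for intersection cohomology. One object on $D$ suffices, the curvature form $\omega$ of the Griffiths line bundle. It is invariant and closed, and it restricts to a Kähler metric, the *Hodge metric*, on every solution of the IPR.

### The $L^2$ cohomology of a period image

Bakker, Filipazzi, Mauri and Tsimerman [BFMT] have constructed a Baily–Borel compactification $Y^{\mathrm{BB}}$. The first result (Theorem 3.1(a),(b)) is an isomorphism
$$\{\text{closed and coclosed }L^2\ k\text{-forms on }(Y_{\rm reg},\omega)\}\ \simeq\ IH^k(Y^{\mathrm{BB}}),$$
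together with the Hodge and Lefschetz decompositions of the left side.

For a Shimura variety this is Zucker's conjecture [Z2], proved by Looijenga [L1] and Saper–Stern [SS] by means of the group structure. Analogous theorems hold for complete metrics constructed on a resolution [Z1, CKS2, KK, Sap, SZ]. The Hodge metric is neither complete nor locally homogeneous, and it has no known normal form at infinity.

At interior points of $Y$ the problem includes the conjecture of Cheeger, Goresky and MacPherson [CGM], for which the published results concern isolated singularities [Oh, PS, GL]. That case is treated here as one step of the proof.

### The Hodge structure

The second result (Theorem 3.1(c)) is that the Hodge structure defined by harmonic forms is the one defined by Saito [Sa]. For Shimura varieties this was conjectured by Harris and Zucker [HZ] and recently proved by Looijenga [L2]. Shentu and Zhao [SZ] conjectured the analogue for their metrics.

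It follows that the Hodge metric determines the lowest weight part of the mixed Hodge structure of $Y_{\rm reg}$ (Corollary 3.2). It also follows that bounded characteristic cohomology acts on $IH^\bullet(Y^{\mathrm{BB}})$ compatibly with types (Corollary 3.3). The higher weights are not addressed.

### Sources of the method

The spectral gap in Section 5 is that of Donnelly–Fefferman [DF] and Gromov [Gr]. Approximation by complete metrics is used as in [Oh, PS, SZ]. We combine these with Simpson's rescaling of the Higgs field [Si] and with the classical device of continuing $|f|^a$ analytically. Proposition 6.1 is of Paley–Wiener type. The relevance of Mostowski's stratifications [Mo] is noted in [SZ].

The flat lines along boundary fibres in Section 4 come from work of Green, Griffiths and Robles [GGR] and from [BFMT]; the gradient estimates are what we add. Section 4.4 uses a form of Calabi's diastasis. The pencils of high degree in Section 7 are used as in [BFNP].

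**Contents.** 2. Period images and $L^2$ complexes. 3. The main theorem. 4. The Hodge metric near the boundary. 5. Harmonic theory on local models. 6. Comparison of $L^2$ and intersection cohomology. 7. Comparison of Hodge structures. Appendix A. Examples. Appendix B. Local triviality.

## 2. Period images and $L^2$ complexes

Sections 2.1 and 2.2 fix notation and recall known facts.

### 2.1. Period images

A *period image* is the closure $Y\subset\Gamma\backslash D$ of the image of the period map of a polarized integral variation $\mathbb W$ on a smooth connected algebraic variety. It is quasi-projective [BBT].

Put $\mathbb G=\bigotimes_p\bigwedge^{\operatorname{rk}F^p}\mathbb W$. After a Tate twist, $\mathbb G$ has weight $m$ and Hodge types $(m,0),\dots,(0,m)$. The line $F^m\mathbb G$ is the Griffiths bundle $\lambda=\bigotimes_p\det F^p\mathbb W$. If $s$ generates $\lambda$ and $\theta$ is the Higgs field, the Hodge metric on $Y_{\rm reg}$ is
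$$\omega=-i\partial\bar\partial\log|s|^2,\qquad |v|_\omega=|\theta(v)s|/|s|. \tag{2.1}$$

Let $X$ be the normalization of $Y^{\mathrm{BB}}$; the two have the same intersection cohomology. Let $\pi:\tilde X\to X$ be a projective resolution that is an isomorphism over $Y_{\rm reg}$, with complement a simple normal crossing divisor $Z$. The local monodromies are unipotent. We use only the following from [BFMT, Theorems 1.1 and 1.2]:

*The variety $X$ is projective, and the canonical extension $\bar\lambda$ satisfies $\bar\lambda^{k}=\pi^*A$ for some $k>0$ and some ample line bundle $A$ on $X$.*

### 2.2. $L^2$ complexes

More generally, let $X$ be a reduced complex space of pure dimension $n$. Let $U\subset X_{\rm reg}$ be the complement of a nowhere dense closed analytic subset of $X$. Let $\omega$ be a Kähler form on $U$, and $\mathbb V$ a polarized complex variation of Hodge structure on $U$, with its Hodge metric.

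Forms take values in $\mathbb V$. The flat differential is $d$, and its formal adjoint is $\delta$. The operator $\mathsf E$ acts by $p+r$ on $(p,q)$-forms with values in the $r$-th Hodge bundle, and its eigenvalue is called the *type*. Write $d=d'+d''$, where $d''$ preserves type. Let $L=\omega\wedge$, with adjoint $\Lambda$.

In $\int u\wedge\bar v$ the coefficients are contracted with the flat Hermitian form. Define $\star$ by $\langle u,v\rangle=\int u\wedge\overline{\star v}$. It exchanges $d$ and $\pm\delta$. By Weil's formula it lies in the algebra generated by $L$, $\Lambda$ and $\mathsf E$.

*Test forms* are smooth with compact support in $U$. The operator $d_{\min}$ is the closure of $d$ on test forms. The operator $d_{\max}$ is defined on all $u\in L^2$ with $du\in L^2$. The equality $d_{\min}=d_{\max}$ says that Stokes' formula holds for all pairs of such forms. Let $\mathcal L^\bullet_\omega$ be the complex of sheaves on $X$ of forms $u$ such that $u$ and $du$ are square integrable near each point of $X$.

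The intersection complex $IC_X(\mathbb V)$ is normalized to be $\mathbb V$ in degree $0$ on $U$. It is characterized by local conditions, and a morphism of intersection complexes is determined by its restriction to $U$ [GM]. Both facts persist when $\mathbb V$ is tensored with an arbitrary vector space.

### 2.3. Tame metrics

A *cutoff* is a locally Lipschitz function $\chi:U\to[0,1]$ with $|d\chi|_\omega$ bounded. We call $\omega$ *tame on $X$* if each $x\in X$ has a neighborhood $\Omega$, embedded in $\mathbb C^N$ with Euclidean form $\omega_{\rm eu}$, on which the following hold.

- **(T1)** There is a holomorphic function $f$, whose zero set is nowhere dense and contains $\Omega\setminus U$, such that $|f|^\nu\omega_{\rm eu}\le C\omega$ and $|f|^\nu\omega\le C\omega_{\rm eu}$ for some $\nu$ and $C$.
- **(T2)** $\omega=d\eta$ with $|\eta|_\omega$ bounded.
- **(T3)** Every neighborhood of $x$ supports a cutoff that equals $1$ near $x$.

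By (T3) the sheaves $\mathcal L^k_\omega$ are fine. Sums of tame metrics are tame, and so are restrictions of ambient Kähler metrics.

## 3. The main theorem

**Theorem 3.1.** *Let $Y$ be a period image, $\omega$ its Hodge metric, and $X$ the normalization of $Y^{\mathrm{BB}}$. Let $\mathbb V$ be a polarized complex variation of Hodge structure on a dense Zariski open set $U\subset Y_{\rm reg}$.*

**(a)** *The complex of fine sheaves $\mathcal L^\bullet_\omega$ is isomorphic to $IC_X(\mathbb V)$ in the derived category.*

**(b)** *We have $d_{\min}=d_{\max}$. The space $\mathscr H^k$ of $L^2$ $k$-forms killed by $d$ and $\delta$ maps isomorphically onto $IH^k(X,\mathbb V)$. The space $\mathscr H^\bullet$ is stable under $L$, $\Lambda$ and $\mathsf E$.*

**(c)** *Suppose $\mathbb V$ is rational with quasi-unipotent local monodromy. Then the decomposition of $\mathscr H^k$ by type is Saito's Hodge decomposition of $IH^k(X,\mathbb V)$.*

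**Corollary 3.2.** *A class in $H^k(U,\mathbb C)$ lies in $W_k$ if and only if it has a representative that is square integrable for the Hodge metric. It then has a representative in $\mathscr H^k$, whose $(p,q)$-components represent its Hodge components.*

*Proof.* By [Sa], $IH^k(X)\to H^k(U)$ is a morphism of mixed Hodge structures with image $W_k$. ∎

The characteristic complex $\mathcal A/\mathcal I$ of $\Gamma\backslash D$ consists of the sections of a bigraded homogeneous bundle [Ro, §5]. Let $\mathcal C_b$ be the subcomplex of sections that are bounded, together with their differentials, for an invariant metric.

**Corollary 3.3.** *The ring $H^\bullet(\mathcal C_b)$ acts on $IH^\bullet(Y^{\mathrm{BB}})$ for every period image $Y$. A closed element of bidegree $(p,q)$ acts with bidegree $(p,q)$ for Saito's Hodge structure.*

*Proof.* The ideal $\mathcal I$ vanishes on $Y_{\rm reg}$. So elements of $\mathcal C_b$ restrict to bounded forms, and these act on the $L^2$ complex. ∎

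Theorem 3.1 is the combination of the next two results.

**Theorem 3.4.** *The Hodge metric of a period image is tame on $X$.*

**Theorem 3.5.** *Let $\omega$ be any tame metric, in the setting of Section 2.2. Then assertion* (a) *holds. Assertion* (b) *holds if $X$ is compact, and assertion* (c) *holds if $X$ is projective.*

### 3.1. Outline of the proof

Theorem 3.4 is proved in Section 4.

For Theorem 3.5 we make the metric complete at the boundary of a small ball. The $L^2$ cohomology of the ball then lies in degree $n$. This Hilbert space, together with all the norms given by pluriharmonic weights, does not depend on the tame metric (Section 5).

These norms determine the complex of sheaves $\mathcal L_\omega^\bullet$. So it is enough to compute that complex for the Euclidean metric (Section 6). No local product structure for the Hodge metric is needed.

The same argument, applied to families, shows that the Hodge decomposition does not depend on the metric. An adiabatic limit along a pencil then reduces (c) to Zucker's theorem for curves (Section 7).

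## 4. The Hodge metric near the boundary

This section proves Theorem 3.4. We may take $U=Y_{\rm reg}$.

### 4.1. Limit mixed Hodge structures

Take a chart of $\tilde X$ in which $Z=\{z_1\cdots z_r=0\}$. Put $I=\{1,\dots,r\}$, and let $N_i$ be the monodromy logarithms of $\mathbb G$. For $J\subset I$, let $Z_J=\{z_j=0,\ j\in J\}$, with open stratum $Z_J^\circ$. Let $W^J$ be the weight filtration of $N_J=\sum_{j\in J}N_j$, centered at $m$.

The standard frame of the canonical extension identifies its fibres with a fixed polarized space $(H,Q)$. The Hodge filtration becomes a holomorphic family $F(z)$, and a generator of $\bar\lambda$ becomes a vector $s(z)$ spanning $F^m(z)$. We use the following results [Sch, CK, CKS1, Ka].

- **(H1)** For $z\in Z_J$, some translate $\exp(\sum_{i\notin J}c_iN_i)F(z)$ forms with $W^J$ a mixed Hodge structure polarized by $N_J$. The $N_j$, $j\in J$, have type $(-1,-1)$. (On $Z_J^\circ$ this is the limit structure. Elsewhere, apply that case to the nilpotent orbit at $z$.) On $Z_J^\circ$ the primitive parts of $\mathrm{Gr}^{W^J}$ are polarized variations.
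- **(H2)** $W^J$ is a filtration of $(W^I,F(0))$ by mixed Hodge substructures. If $N'$ is a positive combination of all the $N_i$ with $i\notin J$, then $W^I$ induces on $\mathrm{Gr}^{W^J}_l$ the weight filtration of $N'$ centered at $l$.
- **(H3)** Put $t_i=-\log|z_i|$, $t_{r+1}=1$ and $W^j=W^{\{1,\dots,j\}}$. There is a splitting $H=\bigoplus_{\mu\in\mathbb Z^r} H_\mu$ with $W^j_{m+l}=\bigoplus_{\mu_j\le l}H_\mu$. Near $0$, where $t_1\ge\dots\ge t_r$, the squared Hodge norm of $\sum v_\mu$ is comparable to $\sum_\mu|v_\mu|^2\prod_j(t_j/t_{j+1})^{\mu_j}$.

Condition (T1) follows at once. The maps $v\mapsto\theta(v)s$ and $d\pi$ are holomorphic on the logarithmic tangent bundle and injective off $Z$. Now apply (2.1), (H3) and the Łojasiewicz inequality.

Consider the Deligne splitting $I^{p,q}$ of a structure in (H1). We have $0\le p,q\le m$, and $F^m=I^{m,w}$ for some $w\geq 0$. The space $\bigoplus_pI^{p,0}$ is a line, so it equals $N_J^wF^m=I^{m-w,0}$. Since $F^l\cap W^J_l=I^{l,0}$, and the $N_i$ preserve $W^J$,
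$$F^l(z)\cap W^J_l\ne0\iff l=m-w. \tag{4.1}$$
For each $l$ the left side is a closed condition on $z$. Hence $w=w_J$ is constant on $Z_J$.

It follows that $s(z)$ has exact $W^J$-weight $m+w_J$ for all $z\in Z_J$. The vector
$$e_J(z)=N_J^{w_J}s(z)$$
spans the line in (4.1).

For $b\in Z_J^\circ$, the vector $e_J(b)$ is killed by the $N_j$, $j\in J$. So it is the value at $b$ of a single-valued flat section $e_b$ near $b$. The line $\mathbb Ce_b$ does not depend on the chart. Define
$$K(z,b)=Q(s(z),\bar e_b),\qquad s_b=s/K(\cdot,b).$$
Locally on $Z_J^\circ\times Z_J^\circ$, the function $K$ is holomorphic in $z$ and antiholomorphic in $b$. Up to a nonzero constant, $K(b,b)$ is the squared Hodge norm $h_J(s(b))$ in $\mathrm{Gr}^{W^J}_{m+w_J}$. So $s_b$ generates $\bar\lambda$ near $b$. Let $\omega_J=-i\partial\bar\partial\log h_J(s)\ge0$.

### 4.2. Potentials on the resolution

**Lemma 4.2.** *The form $\partial\log|s_b|^2$ is $\omega$-bounded near $b$.*

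*Proof.* Center the chart at $b$. We have $\nabla s_b=\partial\log|s_b|^2\otimes s_b+\theta s_b$ and $Q(s_b,\bar e_b)=1$. Therefore
$$\partial\log|s_b|^2=-Q(\theta s_b,\bar e_b).$$
By (2.1) it suffices to bound $|s|\,|e_b|$. After reordering we work in the region of (H3). Write $w_j=w_{\{1,\dots,j\}}$ and $\rho=\prod_j(t_j/t_{j+1})^{w_j}$.

The subspace $W^j_{m-w_j}=(W^j_{m+w_j-1})^\perp$ is not orthogonal to $s(0)$, so it is not contained in $F^1(0)$. Being a real mixed Hodge substructure, it then contains a nonzero $I^{p,0}$. Thus it contains $e_b$. By (H3), $|e_b|^2\le C/\rho$.

Now write $s=\sum s_\mu$. If $\mu_j\le w_j$ for all $j$, the squared Hodge norm of $s_\mu$ is at most $C\rho$. Otherwise let $j$ be least with $\mu_j>w_j$. Then $s_\mu$ vanishes on $z_1=\dots=z_j=0$, so its coefficients are $O(e^{-t_j})$. This absorbs all the factors $(t_i/t_{i+1})^{\mu_i}$ with $i\ge j$. Hence $|s|^2\le C\rho$. ∎

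### 4.3. Descent to $X$

**Lemma 4.3.** *Let $S$ be a connected, locally closed complex submanifold of $Z_J^\circ$. Then $\omega_J|_S=0$ if and only if $\pi(S)$ is a point. In that case the flat line $\mathbb Ce_b$ is locally constant for $b\in S$.*

*Proof.* Let $S'\subset\tilde X$ be an irreducible projective variety whose generic point lies in the stratum. By Section 4.1, $\bar\lambda$ is the canonical extension of the top Hodge bundle of $\mathrm{Gr}^{W^J}_{m+w_J}$. So the powers of $\omega_J$ compute its intersection numbers on $S'$ [CKS1, (5.23)], [Ko]. Since $\bar\lambda^k=\pi^*A$, the generic rank of $\omega_J|_{S'}$ is $\dim\pi(S')$. In particular $\omega_J$ vanishes on the fibres of $\pi$.

For the converse, let $S'$ be the Zariski closure of $S$. The kernel of $\omega_J|_{S'}$ is the kernel of the algebraic bundle map $v\mapsto\theta(v)[s]$, where $[s]$ is the image of $s$ in the graded variation. On a Zariski open subset this kernel contains $\ker d\pi$ and has the same rank, so the two agree. That subset meets $S$.

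Finally, suppose $\omega_J|_S=0$. Then $[s]$ spans a flat line along $S$. So for $v$ tangent to $S$ there is a scalar $c$ with $\nabla_ve_J-ce_J\in W^J_{m-w_J-1}$. This vector also lies in $F^{m-w_J-1}$, so it vanishes by (4.1). ∎

**Lemma 4.4.** *For each $y\in X$ there is a generator $\sigma_y$ of $A$ near $y$ such that $\pi^*\sigma_y/s_b^k$ is constant near every $b\in\pi^{-1}(y)$.*

*Proof.* We first show that $\mathbb Ce_{b'}=\mathbb Ce_b$ for all $b'\in\pi^{-1}(y)$ near $b$. Center the chart at $b$, and let $b'\in Z_J^\circ$. By Lemma 4.3 we may move $b'$ within a local irreducible component of $\pi^{-1}(y)\cap Z_J$. So we may suppose that $b'$ lies on a holomorphic arc $z(t)$ in the fibre, with $z(0)=0$ and $z(t)\in Z_J^\circ$ for $t\ne0$.

The logarithmic connection on the arc preserves the line spanned by $e_J(z(t))$. Its residue is a multiple of a nilpotent $N'$ as in (H2), so $N'e_J(0)=0$.

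In the structure $(W^I,F(0))$, the vector $e_J(0)$ lies in $I^{m-w_J,\,w_I-w_J}$. Thus $w_I\ge w_J$. Its image in $\mathrm{Gr}^{W^J}_{m-w_J}$ is nonzero and killed by $N'$, so (H2) gives $w_I\le w_J$. Hence $e_J(0)$ spans $I^{m-w_I,0}=\mathbb Ce_b$. A holomorphic flat section of a connection with nilpotent residue is determined by its value at $0$. So the two flat lines agree along the arc.

Let $\sigma$ be any generator of $A$ near $y$. We claim that $\pi^*\sigma/s_b^k$ is constant on $\pi^{-1}(y)$ near $b$. Let $\Sigma$ be the normalization of a projective curve in the fibre, with generic point in $Z_J^\circ$. Near a point $b$ of $\Sigma$ we have $N_J^{w_J}s_b=g\,e_b$ with $g$ holomorphic. So $h_J(s_b)$ is a constant multiple of $\bar g$. Being real, it is constant.

It follows that $\log h_J(\pi^*\sigma)$ extends to a harmonic function on $\Sigma$, which is constant. Thus $\pi^*\sigma/s_b^k$ is locally constant on every curve in the fibre, and the claim follows.

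Rescale each $s_b^k$ to agree with $\pi^*\sigma$ on the fibre. By the first part of the proof, these germs glue on a neighborhood of the fibre. The result descends because $X$ is normal. ∎

Now $k\omega=d(i\,\partial\log|\sigma_y|^2)$. Lemma 4.2 and the compactness of the fibre give (T2).

### 4.4. Cutoffs

Call a compact connected set $\Sigma\subset X$ with more than one point *null* if it is a Hausdorff limit of paths in $U$ whose $\omega$-lengths tend to $0$. If there are no null sets, then disjoint closed subsets of $X$ meet $U$ in sets at positive $\omega$-distance. Distance functions then give (T3).

Suppose a null set $\Sigma$ exists. By taking subpaths, we see that every neighborhood of a point of $\Sigma$ contains a null subset of $\Sigma$. Also, a function that is continuous near $\Sigma$ and has bounded gradient on $U$ is constant on $\Sigma$.

By the first property, an analytic set that contains a null set contains one inside a smooth stratum. Choose a connected, locally closed complex submanifold $S\subset X$ of least dimension containing a null set $\Sigma$. Then $\dim S>0$, and
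$$\text{no nowhere dense analytic subset of an open subset of }S\text{ contains a null set.}\tag{4.5}$$
Off a nowhere dense analytic subset, $S$ lifts locally to a single stratum $Z_J^\circ$. So after shrinking $S$ and $\Sigma$ we may identify $S$ with such a lift, and assume that $K$ is defined on $S\times S$.

Fix $y\in\Sigma$, and let $y'\in\Sigma$ be close to $y$. Near $y'$ the holomorphic function $\sigma_y/\sigma_{y'}$ has bounded gradient, by Lemma 4.2. So it is constant on a null subset of $S$. By (4.5) it is constant on $S$ near $y'$. There it is a multiple of $(K(\cdot,y')/K(\cdot,y))^k$. Hence
$$K(x,y')\,K(y,y)=K(x,y)\,K(y,y')\qquad\text{for all }x\in S .$$
This condition is antiholomorphic in $y'$, so by (4.5) it holds for all $y'\in S$. Taking $y'=x$ gives $\omega_J|_S=0$, which contradicts Lemma 4.3. This proves Theorem 3.4. ∎

## 5. Harmonic theory on local models

The main results of this section are Theorems 5.1 and 5.2.

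A *local model* is a Kähler manifold $(M,\omega)$ of dimension $n$, with a polarized variation $\mathbb V$ and a holomorphic function $f$ satisfying $0<|f|\le e^{-1}$. Writing $\psi=\log|f|$, we require that:

- $|df|\le C|f|^{-\nu}$ for some $C$ and $\nu$;
- $\omega=d\eta$ with $|\eta|$ bounded;
- the metrics $\omega^\epsilon=\omega+\epsilon\, i\partial\psi\wedge\bar\partial\psi/\psi^2$ are complete for $0<\epsilon\le1$.

Let $\mathcal D^\bullet$ be the domain of $d_{\max}$, and let $H(\omega)=H^n(\mathcal D^\bullet)$. For a bounded real pluriharmonic function $\phi$, put $\|u\|_\phi=\|e^\phi u\|$. The same symbol denotes the quotient norm on $H(\omega)$.

**Theorem 5.1.** *The following hold on a local model.*

**(a)** *$d_{\min}=d_{\max}$, and the Laplacian commutes with $L$, $\Lambda$ and $\mathsf E$.*

**(b)** *$\mathcal D^\bullet$ has cohomology only in degree $n$. Every exact $u$ equals $dv$ for some $v$ with $\|v\|_\phi\le C\|u\|_\phi$, where $C$ depends only on $n$ and $\sup|\eta|$. The representative of a class that minimizes $\|\cdot\|_\phi$ is killed by $L$ and $\Lambda$.*

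**(c)** *For every $b>0$, the classes of closed forms in $|f|^bL^2$ are dense in $H(\omega)$.*

**Theorem 5.2.** *Let $\omega'=d\eta'$ be a Kähler form on $M$ with $|\eta'|_{\omega'}$ bounded and $\omega'\le C|f|^{-\nu}\omega$. Put $\omega_\tau=\omega+\tau\omega'$ for $0\le\tau\le1$. There are isomorphisms $H(\omega)\simeq H(\omega_\tau)$ that preserve all the norms $\|\cdot\|_\phi$.*

Each $\omega_\tau$ defines a local model. The constant in Theorem 5.1(b) is uniform in $\tau$, because $|\eta+\tau\eta'|_{\omega_\tau}$ is uniformly bounded. The two theorems are proved in Sections 5.2 and 5.3.

### 5.1. The complete metrics

For any real pluriharmonic $\phi$, put
$$d_\phi=e^\phi d\,e^{-\phi},\qquad T_\phi=\sqrt2\,(d''-\partial\phi\wedge).$$
Let $\delta_\phi$ and $\Delta_\phi$ be the formal adjoint and the Laplacian of $d_\phi$. The connection $d_\phi$ defines a harmonic bundle. So for every Kähler metric [Si, §§1–2],
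$$T_\phi^2=0,\qquad \Delta_\phi=T_\phi T_\phi^*+T_\phi^*T_\phi,\qquad[\Delta_\phi,L]=0 .$$
Since $\partial\phi\wedge$ raises the type by one,
$$T_{a\phi}=a^{\mathsf E}\,T_\phi\,a^{-\mathsf E}\qquad(a>0).\tag{5.3}$$

For the complete metric $\omega^\epsilon$, the minimal and maximal extensions of these operators agree. The resolvent $(1+\Delta_\phi)^{-1}$ commutes with $d_\phi$, $T_\phi$, $L$ and their adjoints.

We have $\omega^\epsilon=d\eta^\epsilon$ with $|\eta^\epsilon|_{\omega^\epsilon}$ bounded uniformly in $\epsilon$. For a test form $u$ of degree less than $n$, in the metric $\omega^\epsilon$,
$$\|u\|^2\le\|Lu\|^2=\langle\eta^\epsilon\wedge u,\delta_\phi Lu\rangle+\langle\eta^\epsilon\wedge d_\phi u,Lu\rangle\le C\|u\|\,\langle\Delta_\phi u,u\rangle^{1/2}.$$
The Lefschetz isomorphisms carry this gap to the degrees greater than $n$. The nonzero spectrum in degree $n$ occurs in degree $n-1$ or $n+1$. So there is $c>0$, depending only on $n$ and $\sup|\eta|$, such that
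$$\operatorname{spec}\Delta_\phi\subset\{0\}\cup[c,\infty),\quad\text{and }\ker\Delta_\phi\text{ lies in degree }n.\tag{5.4}$$

Identify $L^2(\omega^\epsilon)$ with $L^2=L^2(\omega)$ by the pointwise positive isometry $J_\epsilon$. It preserves degree and type, and tends to $1$ smoothly on compact sets. All operators now act on $L^2$.

**Lemma 5.5.** *Let $\epsilon_j\to0$, and let $\phi_j\to\phi$ locally uniformly. Suppose that the resolvents $R_j$ of $(\omega^{\epsilon_j},\phi_j)$ converge weakly to $R$, and that $R$ maps test forms into the domain of $(d_{\phi,\max})^*$.*

*Then $R$ is the resolvent of the Laplacian of $d_{\phi,\max}$. This Laplacian commutes with $L$ and satisfies (5.4). The resolvents and the harmonic projections converge strongly.*

*Proof.* For a test form $g$, passing to the limit gives
$$d_\phi Rg=Rd_\phi g,\qquad\delta_\phi Rg=R\delta_\phi g,\qquad R(1+\Delta_\phi)g=g .$$
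Together with the hypothesis, this proves the first assertion. Next,
$$\langle R_jg,g\rangle=\|R_jg\|^2+\|d_{\phi_j}R_jg\|^2+\|\delta_{\phi_j}R_jg\|^2,$$
and $R$ satisfies the same identity. Each term on the right is weakly lower semicontinuous, so each converges. Hence $R_j\to R$ strongly. The remaining assertions follow from (5.4) and the functional calculus. ∎

The hypothesis on domains is automatic once $d_{\phi,\min}=d_{\phi,\max}$, because $\delta_\phi Rg\in L^2$.

**Lemma 5.6.** *Let $\mathsf E$ be a bounded self-adjoint operator on a Hilbert space, and $G$ a closed subspace. The orthogonal projection onto $a^{\mathsf E}G$, for $a>0$, extends holomorphically to the sector $|\arg a|<1/(2+2\|\mathsf E\|)$. The extension has norm at most $2$.*

*Proof.* Let $\Pi$ be the projection onto $G$. The extension is
$$a^{\mathsf E}\,\Pi\,(\Pi a^{2\mathsf E}\Pi|_G)^{-1}\,\Pi\, a^{\mathsf E}.$$
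It is the idempotent with image $a^{\mathsf E}G$ and kernel $a^{-\mathsf E}G^\perp$. To bound it, replace $G$ by $|a|^{\mathsf E}G$ and assume $|a|=1$. Then $\operatorname{Re}a^{2\mathsf E}\ge1/2$. ∎

### 5.2. Proof of Theorem 5.1

*Step 1: analytic families.* Consider the pair $(\omega^\epsilon,a\psi)$. Let $R_{a,\epsilon}$ be its resolvent, $P_{a,\epsilon}$ its harmonic projection, and $\Pi_{a,\epsilon}$ the projection onto the graph of $T=T_{a\psi}$. On test forms,
$$\Pi=\begin{pmatrix}1-RT^*T&RT^*\\ RT&RTT^*\end{pmatrix},\qquad\text{so}\qquad R=\Pi^{11}-\Pi^{22}.\tag{5.7}$$
Also $P$ is the difference of the projections onto $\ker T$ and $\overline{\operatorname{im}T}$.

By (5.3) and Lemma 5.6, $R_{a,\epsilon}$ and $P_{a,\epsilon}$ extend holomorphically to a fixed sector, with norm at most $4$. By Montel's theorem they converge weakly, along a sequence $\epsilon\to0$, to holomorphic families $R_a$ and $P_a$.

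*Step 2: the limit is the maximal extension.* Let $u\in\mathcal D^\bullet$. We have $\omega\le\omega^\epsilon\le C|f|^{-2\nu-2}\omega$. So for large $a$ the form $|f|^au$ lies in the domain of $d_{a\psi}$ for $\omega^\epsilon$, with image $|f|^adu$. Moreover $J_\epsilon|f|^a\to|f|^a$ strongly, by dominated convergence. Since $R_{a,\epsilon}$ commutes with $d_{a\psi}$, every test form $g$ satisfies
$$\langle R_a|f|^adu,\,g\rangle=\langle R_a|f|^au,\,\delta_{a\psi}g\rangle\qquad(a\gg0).$$
Both sides are real analytic in $a>0$. Therefore the identity holds for all $a>0$.

Let $R$ be a weak limit of the $R_a$ as $a\to0$. Then $\langle du,Rg\rangle=\langle u,R\delta g\rangle$, so $Rg$ lies in the domain of $d_{\max}^*$. By a diagonal argument and Lemma 5.5, $R=(1+\Delta_{\max})^{-1}$. Hence $R_a\to R$ weakly as $a\to0$.

Choose $a_j\to0$. Then choose $\epsilon_j\to0$ so that
$$R_{a_j,\epsilon_j}-R_{a_j},\qquad R_{2a_j,\epsilon_j}-R_{2a_j},\qquad P_{a_j,\epsilon_j}-P_{a_j}$$
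all tend weakly to $0$. By Lemma 5.5, both $R_{a_j,\epsilon_j}$ and $R_{2a_j,\epsilon_j}$ tend strongly to $R$. Also $P_{a_j}$ tends weakly to the harmonic projection $P$ of $\Delta_{\max}$.

*Step 3: the limit preserves type.* By (5.7), $\Pi_{a_j,\epsilon_j}$ and $\Pi_{2a_j,\epsilon_j}$ have the same strong limit $\Pi$. By (5.3),
$$\Pi_{2a,\epsilon}\,2^{\mathsf E}\,\Pi_{a,\epsilon}=2^{\mathsf E}\,\Pi_{a,\epsilon}.$$
So $\Pi2^{\mathsf E}\Pi=2^{\mathsf E}\Pi$. Taking adjoints shows that $\Pi$ commutes with $\mathsf E$. Hence so does $R$.

Thus $R$ commutes with $L$, $\Lambda$ and $\mathsf E$, and therefore with $\star$. The domain of $\Delta_{\max}$ lies in that of $d_{\max}^*=\delta_{\min}$. Being stable under $\star$, it also lies in that of $d_{\min}$. It is a core for $d_{\max}$, so (a) follows.

*Step 4: proof of (b).* For bounded $\phi$, part (a) gives $d_{\phi,\min}=d_{\phi,\max}$. Apply Lemma 5.5 with $\phi_j=\phi$. The vanishing and the estimate follow from (5.4). If $h$ is a minimal representative, then $e^\phi h$ is $\Delta_\phi$-harmonic. So are its images under $L$ and $\Lambda$, and these vanish by (5.4).

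*Step 5: proof of (c).* Let $u$ be harmonic and orthogonal to all closed $v\in|f|^bL^2$. The harmonic form $h=\star u$ satisfies $\int h\wedge\bar v=0$ for these $v$. By the Hahn–Banach theorem, $|f|^bh$ is an $L^2$ limit of forms $|f|^bdg$ with $g$ a test form.

For large $a$ it follows that $|f|^ah$ is a limit of $d_{a\psi}$-exact forms in $L^2(\omega^\epsilon)$. Hence $P_a(|f|^ah)=0$ for large $a$. By analyticity this holds for all $a>0$. Taking $a=a_j\to0$ gives $h=Ph=0$. ∎

### 5.3. Proof of Theorem 5.2

Diagonalizing $\omega'$ at a point gives, for any form $h$,
$$\frac{d}{d\tau}\Big(|h|^2_{\omega_\tau}\,dV_{\omega_\tau}\Big)=\Big(\langle\omega'\wedge h,L_\tau h\rangle-\langle\omega'\wedge\Lambda_\tau h,h\rangle\Big)\,dV_{\omega_\tau}.\tag{5.8}$$

Fix $\phi$ and a closed $n$-form $h\in|f|^bL^2(\omega)$, with $b$ large. Let $h_\tau$ be the minimal representative of its class for $\omega_\tau$, and let $q(\tau)$ be the squared weighted norm of $h_\tau$. By Theorem 5.1(b), the right side of (5.8) vanishes on $h_\tau$. So on compact subsets of $(0,1]$,
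$$q(\tau')\le\big(1+C|\tau'-\tau|^2\big)\,q(\tau).$$
Hence $q$ is constant on $(0,1]$.

For a test form $g$, dominated convergence gives $\limsup_{\tau\to0}q(\tau)\le\|h+dg\|^2_\phi$. By Theorem 5.1(a), the infimum of the right side is $q(0)$.

Conversely, $h_\tau=h+dv_\tau$ with $v_\tau$ uniformly bounded in $L^2(\omega_\tau)$. A weak limit on compact sets gives $v\in\mathcal D^{n-1}$ with $\|h+dv\|_\phi^2\le\liminf q(\tau)$. So $q$ is constant on $[0,1]$.

By Theorem 5.1(c), the classes of such forms $h$ are dense in every $H(\omega_\tau)$. The identity map on these forms therefore extends to the required isomorphisms. ∎

## 6. Comparison of $L^2$ and intersection cohomology

This section proves assertions (a) and (b) of Theorem 3.5.

Let $\omega$ be tame and $x\in X$. The case $n=0$ is trivial, so assume $n>0$. Rescale so that $x=0$ and $\Omega=X\cap\{|z|<3\}$ is relatively compact in a chart as in Section 2.3. We may assume $f(x)=0$ and $|f|\le e^{-1}$.

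Choose a smooth convex function $F$ on $[0,9)$ that vanishes on $[0,4]$, tends to $\infty$, and satisfies $F'^2\le CF''$. Put
$$M=\Omega\setminus\{f=0\},\qquad\hat\omega=\omega+i\partial\bar\partial F(|z|^2).$$
The function $F(|z|^2)$ has bounded gradient for $\hat\omega$. The function $F(|z|^2)+\log(-\psi)$ is proper on $M$ and has bounded gradient for $\hat\omega^\epsilon$. So $(M,\hat\omega)$ is a local model.

The metrics $\hat\omega$ and $\omega$ agree on $\Omega'=X\cap\{|z|<2\}$. By Theorem 5.1(a) and (T3), replacing $U$ by $M$ does not change $\mathcal L_\omega$ on $\Omega'$.

### 6.1. Recovering the sheaf from its weighted norms

Let $x_1,\dots,x_{2N}$ be real coordinates on $\mathbb C^N$. For $\xi\in\mathbb Z^{2N}$, let $\|\cdot\|_\xi$ be the norm with weight $\phi=\sum\xi_jx_j$. On $\mathcal D^k$ use the corresponding graph norms.

Let $V$ be $\mathcal D^k$ or $H(\hat\omega)$. Define a subsheaf $\mathcal B(V)$ of the constant sheaf $V^{\mathbb Z^{2N}}$ on $\Omega'$. Its stalk at $y$ consists of the families $(u_\xi)$ with
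$$\|u_\xi\|_\xi\le Ce^{\xi\cdot y-r|\xi|}\qquad\text{for some }C,r>0 .$$
The shifts $S_j$ of the index act on $\mathcal B(V)$. Let $\mathrm{Kos}(V)$ be the Koszul complex of the operators $1-S_j$, placed in degrees $-2N,\dots,0$.

**Proposition 6.1.** *On $\Omega'$ we have $\mathcal L^\bullet_\omega\simeq\mathrm{Kos}(H(\hat\omega))[-n]$. In particular $\mathcal L_\omega^\bullet$ has no cohomology sheaves above degree $n$. Every germ of a closed $n$-form is cohomologous to a series of closed elements of $\mathcal D^n$ that converges in $L^2$ near the point.*

*Proof.* By the uniform estimate of Theorem 5.1(b), the complex $\mathcal B(\mathcal D^\bullet)$ has cohomology only in degree $n$. There it equals $\mathcal B(H(\hat\omega))$. So it suffices to show that the sum map $(u_\xi)\mapsto\sum u_\xi$ makes $\mathrm{Kos}(\mathcal D^k)$ a resolution of $\mathcal L^k_\omega$. We check this at a point, which we translate to the origin.

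Consider families indexed by $(\xi_{j+1},\dots,\xi_{2N})$ of forms on $M\cap\{|x_1|,\dots,|x_j|<r\}$, with weighted graph norms $O(e^{-r|\xi|})$. Let $\mathcal B_j$ be the direct limit of these spaces as $r\to0$. Then $\mathcal B_0$ is the stalk of $\mathcal B(\mathcal D^k)$, and $\mathcal B_{2N}$ is the stalk of $\mathcal L^k_\omega$. It is enough to prove that
$$0\longrightarrow\mathcal B_{j-1}\xrightarrow{\,1-S_j\,}\mathcal B_{j-1}\xrightarrow{\ \sum_{\xi_j}\ }\mathcal B_j\longrightarrow0$$
is exact. We suppress the other indices and write $l=\xi_j$.

For surjectivity, multiply by a cutoff that equals $1$ near $\{x_j=0\}$ and is supported in $\{|x_j|<r\}$. Such a cutoff exists by (T3) and compactness. Place the result in the index $l=0$.

For injectivity, suppose $u_l$ is independent of $l$. Letting $l\to\pm\infty$ shows that it vanishes on $\{\pm x_j\ge0\}$.

Finally, suppose $\sum_lu_l=0$ on $\{|x_j|<\rho\}$, where $\rho\le r/4$. Define
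$$v_l=-\sum_{i>l}u_i\ \text{ on }\{x_j>-\rho\},\qquad v_l=\sum_{i\le l}u_i\ \text{ on }\{x_j<\rho\}.$$
These agree on the overlap, and $v_l-v_{l-1}=u_l$. For $l\ge0$, estimate separately on $\{x_j>-\rho\}$ and on its complement. This gives
$$\|v_l\|_l\le C\sum_{i>l}e^{\rho(i-l)-ri}+C\sum_{i\le l}e^{-\rho(l-i)-r|i|}\le C'e^{-\rho l}.$$
The case $l<0$ is symmetric. ∎

### 6.2. The Euclidean metric

**Proposition 6.2.** *For $\omega=\omega_{\rm eu}$, the complex $\mathcal L=\mathcal L^\bullet_\omega$ is isomorphic to $IC(\mathbb V)$ near $x$.*

*Proof.* We use induction on $n$. By Lemmas B.1 and B.3, near each point $x'\ne x$ the complex $\mathcal L$ is the pullback of the corresponding complex on a slice of smaller dimension. So it is the intersection complex on a punctured neighborhood of $x$.

Consequently, for small balls $\Omega_r$ about $x$, the groups $H^k(\Omega_r,\mathcal L)$ and $H^k_c(\Omega_r,\mathcal L)$ do not depend on $r$. They are the stalk and costalk cohomology at $x$. By [GM] it remains to prove that
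$$H^k(\Omega_r,\mathcal L)=0\ \ (k\ge n),\qquad H^k_c(\Omega_r,\mathcal L)=0\ \ (k\le n).\tag{6.3}$$

We claim that every closed $h\in\Gamma_c(\Omega_r,\mathcal L^k)$ is exact in $\mathcal D^\bullet$. For $k\ne n$ this is Theorem 5.1(b).

For $k=n$, Lemma B.2 gives $h=d\alpha$, where $\alpha$ has compact support in $\Omega_r$ and $|f|^b\alpha\in\mathcal D^{n-1}$ for large $b$. Let $v$ be a closed $n$-form in $|f|^{b'}L^2$, with $b'\gg b$. Stokes' formula for $|f|^b\alpha$ and $|f|^{-b}v$ gives $\int h\wedge\bar v=0$. The classes of these $v$ are dense in $H(\hat\omega)$, by Theorem 5.1(c). The pairing on $H(\hat\omega)$ is nondegenerate, because $\star$ preserves harmonic forms. This proves the claim.

Thus $H^k_c(\Omega_r,\mathcal L)\to H^k(\Omega_r,\mathcal L)$ is zero. So $H^k(\Omega_r,\mathcal L)$ embeds in $IH^k(\Omega_r\setminus x,\mathbb V)$ and has finite dimension. Hence $d$ has closed range on the Fréchet space of locally $L^2$ forms on $\Omega_r$. By Theorem 5.1(a), its transpose is $\pm d$ on $\Gamma_c(\Omega_r,\mathcal L)$. By the closed range theorem, integration gives a perfect pairing
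$$H^k(\Omega_r,\mathcal L)\times H_c^{2n-k}(\Omega_r,\mathcal L)\to\mathbb C .$$

By Proposition 6.1, the first factor vanishes for $k>n$. For $k=n$ and small $r$, any class is represented by a convergent series of closed elements of $\mathcal D^n$. By the claim, each term pairs to zero with $H^n_c(\Omega_r,\mathcal L)$. So the class vanishes. This proves the first half of (6.3), and duality gives the second. ∎

### 6.3. Proof of Theorem 3.5(a),(b)

Form the local models of $\omega$, $\omega+\omega_{\rm eu}$ and $\omega_{\rm eu}$, with the same $f$ and $F$. By (T1) and (T2), Theorem 5.2 applies twice. It gives
$$H(\hat\omega)\simeq H(\hat\omega+\omega_{\rm eu})\simeq H(\hat\omega_{\rm eu}),$$
preserving every norm $\|\cdot\|_\xi$. By Propositions 6.1 and 6.2, $\mathcal L_\omega$ is locally isomorphic to the intersection complex. It restricts to $\mathbb V$ on $U$, so (a) follows.

Now let $X$ be compact. A partition of unity by cutoffs reduces the equality $d_{\min}=d_{\max}$ to Theorem 5.1(a).

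Consider the form $\mathfrak q(u,v)=\langle du,dv\rangle+\langle\delta u,\delta v\rangle$. A bounded operator $B$ commutes with $\Delta$ if and only if $B$ and $B^*$ preserve the domain of $\mathfrak q$ and $\mathfrak q(Bu,v)=\mathfrak q(u,B^*v)$. For the pointwise operators $L$, $\Lambda$ and $\mathsf E$ this condition is local on $X$. So it too follows from Theorem 5.1(a).

By (a), the $L^2$ cohomology is $IH^\bullet(X,\mathbb V)$. It has finite dimension, so it is represented by harmonic forms. ∎

## 7. Comparison of Hodge structures

This section proves Theorem 3.5(c). Say that a class in $IH^k(X,\mathbb V)$ has *$\omega$-type $p$* if its harmonic representative has type $p$. By (b), this holds as soon as some closed $L^2$ representative has type $p$.

### 7.1. Independence of the metric

**Proposition 7.1.** *For compact $X$, the decomposition by $\omega$-type does not depend on the tame metric $\omega$.*

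*Proof.* It suffices to compare $\omega$ with $\omega+\omega'$, where $\omega'$ is tame. Put $\omega_\tau=\omega+\tau\omega'$. For $0<\tau\le1$ these metrics define the same $L^2$ complex, and hence the same decomposition.

Let $\mathcal U$ be the fine complex of families $(u_\tau)_{0<\tau\le1}$ such that $u_\tau$ and $du_\tau$ are bounded in $L^2(\omega_\tau)$, locally on $X$ and uniformly in $\tau$. Let $\mathcal U_0$ be the analogous complex for the constant family $\omega$.

The proof of Proposition 6.1 applies to both complexes, with supremum norms, because the constants are uniform in $\tau$. By Theorem 5.2, the two resulting spaces of bounded families of classes agree, together with all their norms. So $\mathcal U$ and $\mathcal U_0$ are locally isomorphic.

Let $\ell^\infty$ be the space of bounded functions of $\tau$. The map $\mathcal L_\omega\otimes\ell^\infty\to\mathcal U_0$ is a quasi-isomorphism. Indeed, the cohomology of $\mathcal L_\omega$ on a small ball is finite dimensional and equals the stalk cohomology. So, by the open mapping theorem, a bounded family of exact forms is $d$ of a bounded family on a smaller ball. Therefore
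$$\mathcal U\simeq IC_X(\mathbb V)\otimes\ell^\infty,\qquad H^k(X,\mathcal U)=IH^k(X,\mathbb V)\otimes\ell^\infty .$$

Evaluation at $\tau$ is a morphism $\mathcal U\to\mathcal L_{\omega_\tau}$. The weak limit along an ultrafilter tending to $0$ is a morphism $\mathcal U\to\mathcal L_\omega$. Both are determined by their restrictions to $U$. So on cohomology they act by evaluation and by the ultralimit on $\ell^\infty$.

Let $c$ have $\omega_1$-type $p$. The class $c\otimes1$ has a bounded family of representatives. So the harmonic representatives $h_\tau$ of $c$ also form a bounded family, and its class is $c\otimes1$. Its weak limit is closed, has type $p$, and represents $c$ in $\mathcal L_\omega$. ∎

### 7.2. Slicing

We may now assume that $X\subset\mathbb P^N$ and that $\omega$ is the Fubini–Study metric. For a general pencil of hyperplanes, let $X'\subset X\times\mathbb P^1$ be the incidence variety. Let $g:X'\to\mathbb P^1$ be the projection, with fibres $X_s$. Give $X'$ the metric $\omega'=\omega+g^*\omega_{\mathbb P^1}$.

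**Lemma 7.2.** *A closed $L^2$ form on $X$ pulls back to a closed $L^2$ form on $X'$ for almost every pencil. A closed $L^2$ form on the preimage in $X'$ of a disc restricts to a closed $L^2$ form on $X_s$ for almost every $s$. In both cases the resulting class is almost always the pullback in intersection cohomology.*

*Proof.* Pullback multiplies the density of the $L^2$ norm by at most $1+|dg|_\omega^2$. This factor is $O(\mathrm{dist}^{-2})$ near the axis of the pencil, which has real codimension $4$. Its average over all pencils is therefore bounded. So the assertions about $L^2$ norms follow from Fubini's theorem.

For the last assertion, take a countable basis of open sets $\Omega_i$ with finite dimensional intersection cohomology. Choose subcomplexes of $\mathcal L(\Omega_i)$ of countable dimension that contain the given form, are compatible with restriction, and have the same cohomology as $\mathcal L(\Omega_i)$. They generate a quasi-isomorphic subcomplex of $\mathcal L$.

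For almost every parameter, pullback is a morphism of complexes on this subcomplex. By transversality it is a morphism of intersection complexes. It is the identity on $\mathbb V$, so it is the canonical one. ∎

Let $j:C\hookrightarrow\mathbb P^1$ be a Zariski open set over which the groups $\mathcal V^i_s=IH^i(X_s,\mathbb V)$ form variations of Hodge structure.

**Lemma 7.3.** *Let $n\geq1$. After a Veronese embedding of large degree, a general pencil satisfies $Rg_*IC_{X'}(\mathbb V)\simeq\bigoplus_i j_*\mathcal V^i[-i]$.*

*Proof.* Treat each simple summand of $IC_X(\mathbb V)$ separately. The Radon transform is an equivalence on perverse sheaves modulo constant sheaves [Br]. So, by the decomposition theorem, the direct image under the universal hyperplane section is a sum of shifted constant sheaves and at most one other shifted simple perverse sheaf.

Suppose that no nonconstant summand has full support. By the invariant cycle theorem, the cohomology of a general section is then a quotient of that of $X$. But its Euler characteristic is a polynomial of degree $n$ in the Veronese degree. This is impossible in large degree.

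So all the summands have full support. Their restrictions to a general line are intermediate extensions. ∎

### 7.3. Proof of Theorem 3.5(c)

We use induction on $n$, the case $n=0$ being trivial. It suffices to show that a class $c$ of $\omega$-type $p$ has type $p$ for Saito's structure.

In degrees less than $n$ this follows from Lemma 7.2 and the weak Lefschetz theorem. By the hard Lefschetz theorem we may therefore assume that $c$ has degree $n$ and $Lc=0$. Then $c$ restricts to zero on the general $X_s$.

Take a pencil as in Lemmas 7.2 and 7.3, and put $\mathcal V=\mathcal V^{n-1}$. The Leray spectral sequence gives a morphism of Saito's Hodge structures
$$\kappa:\ IH^n(X,\mathbb V)\cap\ker L\longrightarrow H^1(\mathbb P^1,j_*\mathcal V)\subset H^1(C,\mathcal V).$$
It is injective. Indeed, by Lemma 7.3 a class in its kernel pulls back to the Gysin image of a class on a general fibre. Pushing forward to $X$ shows that the class lies in $L\cdot IH^{n-2}$, so it vanishes.

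Saito's structure on $H^1(\mathbb P^1,j_*\mathcal V)$ is Zucker's [Z1, Sa]. The $L^2$ norm of a $1$-form on a curve does not depend on the metric. So it suffices to represent $\kappa(c)$ on $C$ by a closed $L^2$ form of type $p$.

*The adiabatic limit.* Put $\omega_t=\omega'+t\,g^*\omega_{\mathbb P^1}$ for $t\ge0$. Let $u_t$ be the $\omega_t$-harmonic representative of the pullback of $c$. It has type $p$. Its class is killed by $\omega$ and by $g^*\omega_{\mathbb P^1}$, so $u_t$ is killed by $L_t$ and $\Lambda_t$. By the argument following (5.8), its $\omega_t$-norm is independent of $t$.

Decompose $u_t=u_t^0+u_t^1+u_t^2$ orthogonally, according to the number of factors $dg$ and $d\bar g$. With $\mu=1+t|dg|^2$, the squared norm is
$$\int\big(\mu|u^0_t|^2+|u^1_t|^2+\mu^{-1}|u_t^2|^2\big)\,dV_{\omega'} .$$
So $|dg|\,u_t^0\to0$ in $L^2$ as $t\to\infty$. Along a sequence, $u_t^1$ converges weakly to a form $u$ of type $p$. For a smooth form $\beta$ of positive degree on $\mathbb P^1$ and any $w\in L^2$, it follows that
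$$\int u_t\wedge\overline{g^*\beta\wedge w}\ \longrightarrow\ \int u\wedge\overline{g^*\beta\wedge w}.\tag{7.4}$$
The limit is zero if $\deg\beta=2$.

Regard $u$ as a $1$-form on $C$ with values in the $(n-1)$-forms on the fibres. Apply (7.4) to $d(g^*\beta\wedge w)$, with $w$ a test form. This shows that the values of $u$ are closed on almost every fibre.

Their classes define a $\mathcal V$-valued $1$-form $\gamma$ on $C$. By induction $\gamma$ has type $p$, and the Hodge norm on $\mathcal V_s$ is comparable to the $L^2$ norm of harmonic representatives, with constants depending only on $n$. By Fubini's theorem, $\gamma$ is square integrable.

*The class of $\gamma$.* Let $\alpha=\sum\beta_i\otimes c_i$ be a closed $\mathcal V$-valued test $1$-form on $C$. Here $c_i$ is a flat section over a disc containing the support of $\beta_i$. Represent $c_i$ by a closed $L^2$ form $v_i$ over that disc.

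Locally on $C$, the $v_i$ are constant combinations of representatives of a basis, modulo exact forms. Since $d\alpha=0$, the form $\sum g^*d\beta_i\wedge v_i$ is locally $-d(g^*\omega_{\mathbb P^1}\wedge w)$ with $w\in L^2$. These $w$ patch by a partition of unity on $C$. So
$$\tilde\alpha=\sum g^*\beta_i\wedge v_i+g^*\omega_{\mathbb P^1}\wedge w$$
is closed, and it lifts $[\alpha]$ in the Leray filtration.

For every $t$, the integral $\int u_t\wedge\overline{\tilde\alpha}$ is the pairing of $\kappa(c)$ with $[\alpha]$. By (7.4) and Lemma 7.2 it converges to $\int_C\gamma\wedge\bar\alpha$, with the same sign convention. By Poincaré duality on $C$, the form $\gamma$ is closed and represents $\kappa(c)$.

This proves Theorem 3.5, and with it Theorem 3.1. ∎

## Appendix A. Examples

### A.1. Subvarieties of Shimura varieties

If $D$ is classical, Theorem 3.1 applies to every closed irreducible algebraic subvariety of $\Gamma\backslash D$. For example, take the closure of the locus of Jacobians with level structure. Its harmonic forms for the Siegel metric compute the intersection cohomology of its closure in the Satake compactification.

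### A.2. The role of the Hodge grading

On the punctured Euclidean disc, give the trivial local system the metric $|z|^{2a}$, with $0<a<1$. This is a harmonic bundle, but not a variation of Hodge structure. The form $dz/z$ is closed, square integrable and not exact, so assertion (a) fails. The step of the proof that is unavailable is (5.3).

## Appendix B. Local triviality

**Lemma B.1.** *Let $A$ be a Riemannian manifold with a metrized local system, and let $B\subset\mathbb R^l$ be bounded, open and convex. Let $\rho$ be a bounded, continuous, positive weight on $B$. Assume that $\rho(x)\le C\rho((1-t)x+ty)$ for $0\le t\le1$ and all $y$ in a fixed ball. Then pullback identifies the $L^2$ cohomology of $A$ with the $\rho$-weighted $L^2$ cohomology of $A\times B$.*

*Proof.* Average the homotopy operators of the straight line contractions to $y$ against a test function on that ball. The result is an integral operator in the variable of $B$. Its kernel is $O(|x-x'|^{1-l})$ and is supported where $\rho(x)\le C\rho(x')$. So it is bounded. ∎

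Now let $\Omega$, $f$ and $M$ be as in Section 6, with the Euclidean metric. Take a projective resolution of $\Omega$ that is an isomorphism over $M$, with normal crossing complement. In adapted coordinates $\zeta_i$, the Schwarz lemma for period maps [Sch] gives
$$|v(\log|e|)|\le C\sum_i|v(\zeta_i)/\zeta_i| \tag{$*$}$$
for flat sections $e$ of $\mathbb V$ and tangent vectors $v$.

**Lemma B.2.** *Let $h\in\Gamma_c(\Omega_r,\mathcal L)$ be closed, with $r$ small. Then $h=d\alpha$ on $M$, where $\alpha$ has compact support in $\Omega_r$ and $|f|^b\alpha\in L^2$ for some $b$.*

*Proof.* Consider the fine complex on the resolution of forms $\alpha$ such that $|f|^b\alpha$ and $|f|^bd\alpha$ are locally $L^2$ for some $b$. By $(*)$ and the Łojasiewicz inequality, it can be defined using flat frames and a product metric in polar coordinates.

Apply Lemma B.1, with $A$ a torus and $\rho$ a monomial in the radii. It shows that the direct image of this complex computes $R\iota_*\mathbb V$, where $\iota:M\to\Omega$ is the inclusion. Since $x\notin M$, we have $H^\bullet_c(\Omega_r,R\iota_*\mathbb V)=0$. ∎

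We use the following theorem of Mostowski [Mo]. *Given finitely many germs of analytic subsets of $(\mathbb C^N,0)$, a neighborhood of $0$ has a compatible complex analytic stratification with the following property: every smooth vector field on a stratum extends locally to a Lipschitz vector field tangent to all strata.*

**Lemma B.3.** *Every $x'\ne x$ in $\Omega$ near $x$ has a neighborhood that is bi-Lipschitz homeomorphic to $\Omega_1\times B$. Here $\Omega_1\subset\Omega$ is an analytic slice of pure dimension less than $n$, and $B$ is a ball. The homeomorphism carries $M$ to $(\Omega_1\cap M)\times B$. Parallel transport along $B$ changes the metric of $\mathbb V$ by a bounded factor.*

*Proof.* Cover the fibre of the resolution over $x$ by finitely many charts. We may choose their coordinates $\zeta_i$ to be quotients of functions holomorphic near $x$. Add $f$ and all these numerators and denominators to the coordinates of the embedding. Take a Mostowski stratification compatible with $\Omega$ and with the coordinate hyperplanes.

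The stratum of $x'$ has positive dimension. Choose a complex linear projection that gives coordinates on it, and let $\Omega_1$ be the fibre of $\Omega$ through $x'$. Extend the real coordinate fields of the stratum. After taking combinations with Lipschitz coefficients, the extensions $v$ lift the coordinate fields. Their flows give the homeomorphism.

A Lipschitz field tangent to $\{z_j=0\}$ satisfies $|v(z_j)|\le C|z_j|$. Hence $|v(\zeta_i)|\le C|\zeta_i|$, and $(*)$ gives the last assertion. ∎

## References

[BBT] B. Bakker, Y. Brunebarbe, J. Tsimerman, *o-minimal GAGA and a conjecture of Griffiths*, Invent. Math. 232 (2023).

[BFMT] B. Bakker, S. Filipazzi, M. Mauri, J. Tsimerman, *Baily–Borel compactifications of period images and the b-semiampleness conjecture*, arXiv:2508.19215.

[BFNP] P. Brosnan, H. Fang, Z. Nie, G. Pearlstein, *Singularities of admissible normal functions*, with an appendix by N. Fakhruddin, Invent. Math. 177 (2009).

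[Br] J.-L. Brylinski, *Transformations canoniques, dualité projective, théorie de Lefschetz, transformations de Fourier et sommes trigonométriques*, Astérisque 140–141 (1986).

[CGG] J. Carlson, M. Green, P. Griffiths, *Variations of Hodge structure considered as an exterior differential system: old and new results*, SIGMA 5 (2009).

[CGM] J. Cheeger, M. Goresky, R. MacPherson, *$L^2$-cohomology and intersection homology of singular algebraic varieties*, Ann. of Math. Stud. 102 (1982).

[CK] E. Cattani, A. Kaplan, *Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure*, Invent. Math. 67 (1982).

[CKS1] E. Cattani, A. Kaplan, W. Schmid, *Degeneration of Hodge structures*, Ann. of Math. 123 (1986).

[CKS2] E. Cattani, A. Kaplan, W. Schmid, *$L^2$ and intersection cohomologies for a polarizable variation of Hodge structure*, Invent. Math. 87 (1987).

[DF] H. Donnelly, C. Fefferman, *$L^2$-cohomology and index theorem for the Bergman metric*, Ann. of Math. 118 (1983).

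[DM] J. Daniel, X. Ma, *Characteristic Laplacian in sub-Riemannian geometry*, arXiv:1304.4808.

[GGR] M. Green, P. Griffiths, C. Robles, *Natural line bundles on completions of period mappings*, preprint (2021).

[GL] D. Grieser, M. Lesch, *On the $L^2$-Stokes theorem and Hodge theory for singular algebraic varieties*, arXiv:math/9902062.

[GM] M. Goresky, R. MacPherson, *Intersection homology II*, Invent. Math. 72 (1983).

[Gr] M. Gromov, *Kähler hyperbolicity and $L_2$-Hodge theory*, J. Differential Geom. 33 (1991).

[HZ] M. Harris, S. Zucker, *Boundary cohomology of Shimura varieties III*, Mém. Soc. Math. Fr. 85 (2001).

[Ka] M. Kashiwara, *The asymptotic behavior of a variation of polarized Hodge structure*, Publ. RIMS 21 (1985).

[KK] M. Kashiwara, T. Kawai, *The Poincaré lemma for variations of polarized Hodge structure*, Publ. RIMS 23 (1987).

[Ko] J. Kollár, *Subadditivity of the Kodaira dimension: fibers of general type*, Adv. Stud. Pure Math. 10 (1987).

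[L1] E. Looijenga, *$L^2$-cohomology of locally symmetric varieties*, Compositio Math. 67 (1988).

[L2] E. Looijenga, *Hodge decomposition of $L_2$-cohomology and intersection cohomology of a Shimura variety*, arXiv:2501.19253.

[Mo] T. Mostowski, *Lipschitz equisingularity*, Dissertationes Math. 243 (1985).

[Oh] T. Ohsawa, *Cheeger–Goresky–MacPherson's conjecture for the varieties with isolated singularities*, Math. Z. 206 (1991).

[PS] W. Pardon, M. Stern, *Pure Hodge structure on the $L_2$-cohomology of varieties with isolated singularities*, arXiv:alg-geom/9711003.

[Ro] C. Robles, *Characteristic cohomology of the infinitesimal period relation*, arXiv:1310.8154.

[Sa] M. Saito, *Modules de Hodge polarisables*, Publ. RIMS 24 (1988); *Mixed Hodge modules*, Publ. RIMS 26 (1990).

[Sap] L. Saper, *$L_2$-cohomology of Kähler varieties with isolated singularities*, J. Differential Geom. 36 (1992).

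[Sch] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. 22 (1973).

[Si] C. Simpson, *Higgs bundles and local systems*, Publ. Math. IHÉS 75 (1992).

[SS] L. Saper, M. Stern, *$L_2$-cohomology of arithmetic varieties*, Ann. of Math. 132 (1990).

[SZ] J. Shentu, C. Zhao, *$L^2$-representation of Hodge modules*, arXiv:2103.04030.

[Z1] S. Zucker, *Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincaré metric*, Ann. of Math. 109 (1979).

[Z2] S. Zucker, *$L_2$ cohomology of warped products and arithmetic groups*, Invent. Math. 70 (1982).
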